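# Finite-time blow-up for the viscous primitive equations without thermal diffusion under a smooth force

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the viscous primitive equations with zero thermal diffusivity can form singularities in finite time, in two and three dimensions, with or without rotation. The data are analytic, there is no heat source, and the body force is $C^\infty$ in space and time through the singular time. The horizontal velocity stays Lipschitz, while the temperature and vertical velocity become unbounded in every Hölder space. The fluid may start from a stably stratified state of rest.

## 1. Introduction

On $\mathbb T^3$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$, consider

$$
\begin{aligned}
&\partial_t\mathbf v+\mathbf v\cdot\nabla_H\mathbf v+w\partial_z\mathbf v-\Delta_H\mathbf v-\nu\partial_z^2\mathbf v+f_0\mathbf v^\perp+\nabla_Hp=\mathbf F,\\
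&\partial_zp=\theta,\qquad \nabla_H\cdot\mathbf v+\partial_zw=0,\\
&\partial_t\theta+\mathbf v\cdot\nabla_H\theta+w(\gamma+\partial_z\theta)=0 .
\end{aligned}\tag{1}
$$

Here $\mathbf v=(v,V)$, $\mathbf v^\perp=(-V,v)$, $\nu\ge0$ and $f_0,\gamma\in\mathbb R$. The total temperature $T=\gamma z+\theta$ is transported. The functions $\mathbf v,p,\mathbf F$ are even in $z$, and $w,\theta$ are odd. This is the usual reflected form of the channel $0<z<\pi$ with impermeable stress-free walls [10].

### Previous results

With full viscosity and diffusivity, strong solutions are global, by the theorem of Cao and Titi [5]. Cao, Li and Titi showed that horizontal viscosity together with either horizontal or vertical diffusivity suffices [3, 4]. See [10] for a survey and [13] for recent work on bounded domains. All these results use some thermal diffusion. For the non-hydrostatic two-dimensional Boussinesq equations, viscosity alone gives global regularity (Hou–Li [9], Chae [6]).

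For (1) in two dimensions, with $\nu,\gamma>0$ and $f_0=0$, $\mathbf F=0$, Luo, Wang and Du [12] proved local well-posedness under strict stratification. Luo and Wang [11] proved global stability for small data. Blow-up is known for the inviscid equations [2, 14]. To my knowledge, no singularity was known for the primitive equations with positive horizontal viscosity, with or without a smooth force.

### New results

We say that $(\mathbf v_0,\theta_0)$ *blows up under $\mathbf F$ at time $t_*$* if (1) has a smooth, $y$-independent solution on $[0,t_*)$ with these data, such that:

1. The norms $\|\mathbf v\|_{W^{1,\infty}}$, $\|w\|_\infty$ and $\|\theta\|_\infty$ stay bounded, and $\mathbf v,w,\theta$ extend smoothly to $t=t_*$ on $\{x\ne0\}$.
2. For both $g=\theta$ and $g=w$, and for all $0<\alpha<1$ and $q>1$,
$$\limsup_{t\uparrow t_*}\|g(t)\|_{C^\alpha}=\limsup_{t\uparrow t_*}\|g(t)\|_{W^{1,q}}=\infty .$$

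In particular, $\theta$ is unbounded in $H^1$ and $\mathbf v$ is unbounded in $H^2$. Smooth solutions of (1) are unique (Section 2), so no global smooth solution has these data and this force.

**Theorem 1.** *Let $\nu\ge0$ and $f_0,\gamma\in\mathbb R$. Let $\mathbf v_0,\theta_0$ be real-analytic functions of $(x,z)$ with the above parities. Assume that $\int_{\mathbb T}v_0\,dz=0$ and that $\gamma z+\theta_0$ is not constant. For every $t^\sharp>0$ there are $t_*\in(0,t^\sharp)$ and a $y$-independent force $\mathbf F\in C_c^\infty([0,\infty)\times\mathbb T^3)$ under which these data blow up at time $t_*$. If $f_0=0$ and $V_0=0$, then $V=0$ and $F_2=0$.*

**Theorem 2.** *For every $r\in\mathbb N$ and $\eta>0$, some steady state $\mathbf v_0=0$, $\theta_0=\lambda\sin\ell z$ of the unforced system blows up in finite time under a smooth force with $\|\mathbf F\|_{C^r([0,t_*]\times\mathbb T^3)}\le\eta$. If $\gamma=0$, one can also require $\|\theta_0\|_{C^r}\le\eta$.*

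Other periods, horizontal viscosities and buoyancy constants reduce to (1) by scaling. Thus Theorem 1 covers the system of [11, 12], started from rest and driven by a smooth force. The solution loses strict stratification before it blows up.

The theorems rule out any proof of large-data regularity for (1) that tolerates a smooth body force. They do not decide the case $\mathbf F=0$, which remains open.

### The mechanism

In a thin vertical strip, horizontal viscosity balances the pressure gradient. Hence $w\approx G\theta$ with $G=(-\partial_z^2)^{-1}$, and there is no smoothing in $x$.

Suppose that on $x=0$ the temperature is bounded but oscillates, with $\theta_z=Nb(z)$ and $N$ large. Put $X=x/\varepsilon$. A vertical velocity $w(X,z)$ acting for a time $h$ creates the temperature perturbation $-hNbw$. This oscillates in $z$, so $G$ hardly sees it.

Now apply a short shear pulse that displaces $X$ by $\delta b(z)$. It adds the term $\delta hNb^2w_X$, which has no such cancellation. The net effect is

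$$w\longmapsto \delta hN\,G(b^2w_X).$$

The physical displacement is only $\varepsilon\delta$, so the pulse needs almost no force. Repeated pulses amplify a negligible seed. A last pulse converts its horizontal gradient into a vertical gradient much larger than $N$, and the process restarts in a thinner strip.

The strategy of successive layers with summable forces is due to Córdoba and Martínez-Zoroa [7]. See also [1], and [8, 15] for unforced porous media flow. The balance $v_x\approx\partial_z^{-1}\theta$ underlies the good unknown of [4]. The amplification resembles the echo chains studied for the viscous Boussinesq equations in [16]. The proof below uses no results from these papers.

## 2. Reduction to one inductive step

From now on the functions we construct are independent of $y$. Let $\partial_z^{-1}f$ be the zero-mean periodic primitive of $f$ minus its vertical mean.

A *flow* is a smooth field $\mathbf v=(v,V)$ on a time interval starting at $0$ which is even in $z$ and satisfies $\int v\,dz=0$ and $\mathbf v(0)=\mathbf v_0$. It determines $w=-\partial_z^{-1}v_x$. It also determines $\theta$, by exact transport of $T$ from $\gamma z+\theta_0$. Its *residual* is

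$$
\mathcal F(\mathbf v)=\Pi\big[\mathbf v_t+v\mathbf v_x+w\mathbf v_z-\mathbf v_{xx}-\nu\mathbf v_{zz}+f_0\mathbf v^\perp\big]+\partial_z^{-1}\theta_x\,e_1,\tag{2}
$$

where $\Pi$ removes the vertical mean of the first component.

The removed mean has $x$-average $-f_0\langle V\rangle$, where $\langle\cdot\rangle$ is the spatial average. Therefore every flow solves (1), with $p=\partial_z^{-1}\theta+p_s(t,x)$ for a suitable $p_s$, and with

$$\mathbf F=\mathcal F-f_0\langle V\rangle e_1,\qquad \tfrac{d}{dt}\langle V\rangle=\langle\mathcal F_2\rangle .$$

So it suffices to control $\mathcal F$.

**Definition.** A flow is *ready at level $n$ at time $s$* if there are an integer $k\ge\exp(4^n)$ and a number $N\in[k^{1/n^2},k]$ such that the following hold on the *window* $s\le t\le s+N^{-7/8}$.

- **(H1)** $|\partial^\alpha_{t,x,z}(\mathbf v,\theta)|\le k^{|\alpha|+1}|\alpha|!^2$ for $|x|\le1/k$ and all $\alpha$.
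- **(H2)** On $x=0$ we have $v=0$, $\ |v_x|+|\theta|\le n$ and $|\theta_z|\le N$.
- **(H3)** $\int_0^\pi\theta_z(t,0,z)^2\sin^2z\,dz\ge \exp(-3^n)N^2$.

**Proposition 3.** *There is $n_0=n_0(\nu,f_0,\gamma)$ with the following property. Let $\bar{\mathbf v}$ be ready at level $n\ge n_0$ at time $s$. Then there is a flow $\mathbf v$, ready at level $n+1$ at a time $s_+>s$, whose window lies in the old window. Up to the end of the new window it satisfies:*

*(a) $(\mathbf v,\theta)=(\bar{\mathbf v},\bar\theta)$ whenever $t\le s$ or $|x|\ge1/k$.*

*(b) $\|\mathcal F(\mathbf v)-\mathcal F(\bar{\mathbf v})\|_{C^n_{t,x,z}}+\sup_t\|\mathbf v-\bar{\mathbf v}\|_{W^{1,\infty}}\le2^{-n}$.*

*(c) At some time in $(s,s_+)$, both $\theta$ and $w$ have norm at least $n$ in $C^{1/n}$ and in $W^{1,1+1/n}$.*

*If $f_0=0$ and $\bar V=0$, then $V=0$.*

**Proof of the theorems.** Start from a flow that is ready at some level at least $n_0$, and iterate. This gives flows $\mathbf v_n$, ready at strictly increasing times $s_n$. Their windows are nested and shrink to a point $t_*$.

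By (a), the flows stabilize on compact subsets of $\{t<t_*\}$ and of $\{t\le t_*,\ x\ne0\}$. By (b), their residuals converge in $C^\infty([0,t_*]\times\mathbb T^2)$. Borel's lemma extends the resulting force smoothly, with compact support in time. The velocity bounds follow from (b), and $\theta$ is bounded because $T$ is transported within $0\le z\le\pi$. The loss of regularity follows from (c). It remains to find a first ready flow.

*Theorem 1.* First take $\mathbf v=\eta_0(t)\mathbf v_0$, where $\eta_0$ falls quickly and smoothly from $1$ to $0$. The temperature $T$ stays analytic and nonconstant. If now $\theta_x\equiv0$, briefly apply a time-dependent multiple of $v=\sin x\cos z$. For this velocity, $\partial_t\theta_x=-\sin x\sin z\,T_z\not\equiv0$ initially. In either case we reach an analytic $\theta_1$ with $\partial_x\theta_1\not\equiv0$.

Next apply the shear $v=\eta_1(t)\cos\ell z$, where $\eta_1$ is a bump of integral one. Then keep $\mathbf v=0$. All this can be done before $s=t^\sharp/2$. The resulting temperature is $\theta_2(x,z)=\theta_1(x-\cos\ell z,z)$. It is holomorphic and uniformly bounded in a strip of width $c/\ell$. As $\ell\to\infty$,

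$$
\ell^{-2}\int_0^\pi\partial_z\theta_2(0,z)^2\sin^2z\,dz\to\frac1{2\pi}\int_0^\pi\!\!\int_0^{2\pi}\partial_x\theta_1(-\cos\phi,z)^2\sin^2\phi\,\sin^2z\,d\phi\,dz .
$$

The limit is positive by analyticity. Take $N=C\ell$ and $k=\ell^2$. The flow is ready at level $n$ if first $n$ and then $\ell$ is large.

*Theorem 2.* The steady state $\mathbf v=0$, $\theta=\sin\ell z$ has zero residual. It is ready at level $n$ at time $0$, with $N=k=\ell\ge\exp(4^n)$. By (b), the final force has $C^n$ norm at most $C2^{-n}$.

Now let $\gamma=0$. Proposition 3 holds with the same $n_0$ if the terms $\mathbf v_t+v\mathbf v_x+w\mathbf v_z$ in (2) are multiplied by $\lambda\in(0,1]$, because its proof only estimates these terms from above. In that case $\lambda\frac d{dt}\langle V\rangle=\langle\mathcal F_2\rangle$. The functions $\lambda(\mathbf v,w,\theta,p)(\lambda t)$ then solve (1) with force $\lambda\mathbf F(\lambda t)$, whose $C^n$ norm is still at most $C2^{-n}$. Choose $\lambda$ small after fixing $\ell$. ∎

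*Uniqueness.* Let $(\mathbf v_d,w_d,\theta_d)$ be the difference of two smooth three-dimensional solutions of (1). Then $\|w_d\|_2\le C\|\nabla_H\mathbf v_d\|_2$, and the pressure term in the energy identity is $-\int\theta_dw_d$. Hence $E=\|\mathbf v_d\|_2^2+\|\theta_d\|_2^2$ satisfies

$$E'+2\|\nabla_H\mathbf v_d\|_2^2\le CE+CE^{1/2}\|\nabla_H\mathbf v_d\|_2 ,$$

and Gronwall's inequality gives $E=0$.

The rest of the paper proves Proposition 3.

## 3. Parameters and norms

Translate time so that $s=0$. Constants $C$ depend only on $\nu,f_0,\gamma$, and $n$ is large. Both $f\lesssim g$ and $f=O(g)$ mean $|f|\le Cn^Cg$. Set

$$
\begin{gathered}
K=\exp(3^n),\qquad \delta=N^{-1/20},\qquad h=N^{-9/10},\\
m=k^{2000},\qquad \tau=m^{-17/20},\qquad \sigma=m^{-3},\qquad L=m^{-5},\\
\varepsilon=k^{-n^2/2},\qquad a=\varepsilon^{2n},\qquad R=L/\varepsilon .
\end{gathered}\tag{3}
$$

Thus $Nh=\delta^{-2}$ and $Nh^2=\delta^{16}$, and $R$ exceeds any fixed power of $m$.

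Put $E_i=a\,e^{n(i+1)}\delta^{-i}$, and let $J$ be the largest index with $E_J\le k^{-20}$. Since $k^{-1/20}\le\delta\le k^{-1/(20n^2)}$ and $k\ge\exp(4^n)$,

$$
1\le J\le20n^5,\qquad E_J\ge k^{-21},\qquad A:=\delta^{-2}E_J\le k^{-19},\qquad \exp(n^73^n)\le\delta^{-1/4}.\tag{4}
$$

Let $t_i=ih$ for $0\le i\le J+1$, and let $s_+=t_{J+1}+\sigma$. We use three phases, each with its own scales $B$ and $M$.

| Phase | Time intervals | $B$ | $M$ |
|---|---|---|---|
| I | $I_i=[t_i,t_{i+1}]$, $0\le i\le J$ | $1$ | $k^5$ |
| II | $I_{J+1}=[t_{J+1},s_+]$ | $1$ | $m$ |
| III | $I_{J+2}=[s_+,s_++\tau]$ | $m^{1/5}$ | $m$ |

All three lie in the old window, because $(J+2)h\le N^{-7/8}$.

Let $X=x/\varepsilon$, $\langle X\rangle=(1+X^2)^{1/2}$ and $\partial_X^{-1}=\int_0^X$. For a flow, write $u=v/\varepsilon$ and $D=\partial_t+u\partial_X+w\partial_z$. Then $u_X+w_z=0$.

For $\partial^\alpha=\partial_t^{\alpha_0}\partial_X^{\alpha_1}\partial_z^{\alpha_2}$ and a radius $\rho\in[\frac12,1]$, define at each time

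$$
|f|_{\alpha,\mu}=\Big(\frac\sigma B\Big)^{\alpha_0}B^{-\alpha_1}M^{-\alpha_2}\sup_{|X|\le R,\ z}\langle X\rangle^{\alpha_1-\mu}|\partial^\alpha f|,
$$

$$
\|f\|_\mu=\sum_\alpha c_\alpha|f|_{\alpha,\mu},\qquad c_\alpha=\frac{\rho^{|\alpha|}}{\alpha!\,|\alpha|!}.
$$

Let $\|f\|'_\mu$ be the part of this sum with $\alpha_0+\alpha_1\ge1$. **When no subscript is shown, $\mu=-\frac12$.** In the original variables,

$$
|\partial_{t,x,z}^\alpha f|\le m^{Cn}(\varepsilon+|x|)^{-\alpha_1}\|f\|_0\qquad\text{for }|\alpha|\le n+2,\ |x|\le L.\tag{5}
$$

**Lemma 4.** *The norms are nonincreasing in $\mu$, and the following hold.*

*(a) $\|fg\|_{\mu+\mu'}\le\|f\|_\mu\|g\|_{\mu'}$ and $\|f\|_\mu\le2R\|f\|_{\mu+1}$.*

*(b) $\frac\sigma B\|f_t\|_\mu+\frac1B\|f_X\|_{\mu-1}+\frac1M\|f_z\|_\mu\lesssim\|f\|_\mu$, if the radius on the left is smaller by $n^{-10}$.*

*(c) $\partial_z^{-1}$ is bounded for $\|\cdot\|_\mu$ and $\|\cdot\|'_\mu$. Also $\|\partial_X^{-1}f\|_{\mu+1}\le C\|f\|_\mu$ for $\mu\in\{-\frac12,0\}$.*

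*(d) $\|f(t)\|_\mu\le\|f(t')\|_\mu+\int_{t'}^t\|f_t\|_\mu$ for $t'\le t$, and likewise with primes. At $t=s_+$, the primed norm of phase III is at most $m^{-1/5}$ times the full norm of phase II.*

*Proof.* Part (a) follows from Leibniz's rule and $\langle X\rangle\le2R$. Part (b) follows from $\sup_j(j+1)^2(\rho'/\rho)^j\le C(\rho-\rho')^{-2}$.

For (c), $\partial_z^{-1}$ commutes with derivatives and is bounded on $L^\infty_z$. For $\partial_X^{-1}$, integrate the weight when $\alpha_1=0$, and shift the index when $\alpha_1\ge1$.

Part (d) holds because $B$ and $M$ are nondecreasing in time, and each primed term contains a factor $B^{-1}$. ∎

**Lemma 5 (transport).** *Suppose that $\kappa=B\|u\|_1+\|w_z\|_0+M\|w\|_0'$ satisfies $\int\kappa\,dt\le n^{-11}$. Let $f$ be smooth and vanish near $t=0$ and near $|X|=R$. Then for $|\mu|\le1$,*

$$\|f(t)\|_\mu\le2\int_0^t\|Df\|_\mu\,dt',$$

*where the radius on the left is smaller by $n^{-10}$.*

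*Proof.* Apply $\partial^\alpha$ and follow the characteristics of $D$. Along them, the logarithmic derivative of $\langle X\rangle^{\alpha_1-\mu}$ is at most $(|\alpha|+1)\kappa$.

A commutator term corresponds to a splitting $\alpha=\alpha'+\alpha''$ with $\alpha'\ne0$. Its weighted size is at most

$$\binom\alpha{\alpha'}\Big(B|u|_{\alpha',1}|f|_{\alpha''+e_X,\mu}+M|w|_{\alpha',0}|f|_{\alpha''+e_z,\mu}\Big).$$

Since $|\alpha'|!\,(|\alpha''|+1)!\le|\alpha|!$, we have $c_\alpha\binom\alpha{\alpha'}\le c_{\alpha'}\,\partial_\rho c_{\alpha''+e}$ for either unit index $e$. Moreover,

$$M\sum_{\alpha'\ne0}c_{\alpha'}|w|_{\alpha',0}\le M\|w\|_0'+\|w_z\|_0 .$$

So any partial sum $Y(t,\rho)=\sum_{|\alpha|\le j}c_\alpha|f|_{\alpha,\mu}$ satisfies

$$\partial_tY\le\|Df\|_\mu+\kappa Y+2\kappa\,\partial_\rho Y,$$

and it does not increase at a change of phase. Let the radius decrease at the rate $2\kappa$, apply Gronwall's inequality, and let $j\to\infty$. ∎

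*Convention on radii.* Section 4 uses Lemmas 4(b) and 5 a bounded number of times. So does each of the $n^8+1$ iterations in Section 5, and so do Sections 6 and 7. The total loss of radius is at most $Cn^{-2}$. We start at $\rho=1$ and suppress $\rho$ from the notation.

Fix functions $\chi,\beta\ge0$ of Gevrey class $3/2$. We require $\operatorname{supp}\chi\subset(-\frac12,\frac12)$, $\chi=1$ on $[-\frac14,\frac14]$, $\operatorname{supp}\beta\subset(0,1)$ and $\int\beta=1$. Put

$$\chi_R=\chi(X/R),\qquad \beta_i(t)=\frac1\sigma\beta\Big(\frac{t-t_i}\sigma\Big),\qquad \omega(t)=1+\frac\delta\sigma\sum_{i=1}^{J+1}\mathbf 1_{(t_i,t_i+\sigma)}(t).$$

Then $\|\chi_R\|_0+\|\partial_X\chi_R\|_{-1}\le C$ and $\int B\omega\,dt\lesssim\delta$.

All velocity perturbations below are supported in $|x|\le L/2$. By (H1) and (H2), $|\bar v|\le(n+1)|x|$ for $|x|\le L$. Hence all temperature perturbations stay supported in $|x|\le 3L/4$, and Proposition 3(a) will hold automatically.

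## 4. The shear pulses

Let $f$ be $\bar{\mathbf v}$, $\bar\theta$, or one of their first derivatives in $x$ or $z$. In our norms, each $\partial_t,\partial_x,\partial_z$ falling on $f$ carries a factor at most $\sigma,2L,k^{-5}$ respectively. Summing (H1) by the multinomial theorem gives

$$
\|f\|_0\le\sup_z|f(t,0,z)|+1,\qquad \|f\|_0'+\big\|f-f|_{x=0}\big\|_0\le Ck^3\sigma .\tag{6}
$$

Define

$$
b(t,z)=\frac{\bar\theta_z(t,0,z)}N,\qquad c=\delta\sum_{i=1}^J\beta_i\,b+\delta\beta_{J+1}\cos mz,\qquad \tilde{\mathbf v}=\bar{\mathbf v}+\varepsilon\chi_R\,c\,e_1 .
$$

The function $c$ is even in $z$ and has zero mean, so $\tilde{\mathbf v}$ is a flow. We have $|b|\le1$, $\|b\|_0\le2$ and $\|c\|_0\le C\omega$. By (H2),

$$\tilde u=\partial_X^{-1}\bar v_x+\chi_Rc,\qquad \tilde w-\bar w=-R^{-1}\chi'(X/R)\,\partial_z^{-1}c .$$

Therefore

$$
\|\tilde u\|_1\lesssim\omega,\qquad \|\tilde w\|_0+\|\tilde w_z\|_0\lesssim1,\qquad \|\tilde w\|_0'\lesssim k^3\sigma,\qquad \|(\tilde{\mathbf v},\tilde{\mathbf v}_x,\tilde{\mathbf v}_z)\|_0\lesssim k^2 .\tag{7}
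$$

In particular $\int\kappa\,dt\lesssim\delta$ for $\tilde D$. Apply Lemma 5 to

$$\tilde D(\tilde\theta-\bar\theta)=-\varepsilon\chi_Rc\,\bar\theta_x-(\tilde w-\bar w)\bar T_z .$$

The right side has $\|\cdot\|_0$ norm $\lesssim\omega k^2/R$. Hence $\|\tilde\theta-\bar\theta\|_0+\|\tilde{\mathbf v}-\bar{\mathbf v}\|_0\le\varepsilon m^6$. Together with (6), this gives

$$
\|\tilde\theta\|_0+\|\tilde T_z-Nb\|_0\lesssim1,\qquad \|\tilde T_X\|_{-1}\lesssim k^2L .\tag{8}
$$

The same computation gives the bound $\varepsilon m^6$ if, with the flows unchanged, the norms are defined using the variable $x/L\in[-1,1]$ in place of $X\in[-R,R]$. For those norms, (5) holds with $L$ in place of $\varepsilon$. So the two differences have $C^{n+2}$ norm at most $\varepsilon m^{Cn}$. By (H1),

$$
\|\mathcal F(\tilde{\mathbf v})-\mathcal F(\bar{\mathbf v})\|_{C^n}\le\varepsilon m^{Cn}.\tag{9}
$$

## 5. The new layer

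### 5.1 A fixed-point formulation

A *profile* is a smooth function $\mathbf P=(P,Q)$ on $[0,s_++\tau]\times[-R,R]\times\mathbb T$ that is even in $z$, vanishes near $t=0$, and satisfies $\int P\,dz=0$. It defines the flow

$$\mathbf v=\tilde{\mathbf v}+\hat{\mathbf v},\qquad \hat{\mathbf v}=\varepsilon\chi_R\,\partial_X^{-1}\mathbf P .$$

Write $\hat u=u-\tilde u$, $\hat w=w-\tilde w$ and $\hat\theta=\theta-\tilde\theta$. We have $\hat{\mathbf v}_x=\chi_R\mathbf P+(\partial_X\chi_R)\partial_X^{-1}\mathbf P$, which equals $\mathbf P$ for $|X|\le R/4$. Thus

$$
\begin{gathered}
\|\hat u\|_{1/2}+\|\hat w\|+\|\hat w_z\|+\|\hat{\mathbf v}_x\|+L^{-1}\|\hat{\mathbf v}\|\lesssim\|\mathbf P\|,\\
\|\hat{\mathbf v}_x-\mathbf P\|_0\lesssim R^{-1/2}\|\mathbf P\| .
\end{gathered}\tag{10}
$$

The seed is

$$S=-a\Big(\int_0^t\beta_0\Big)\chi(X)e^X\cos z,\qquad \|S\|\le Ca .$$

Define a map $\mathcal T$ on profiles by

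$$
\begin{aligned}
\mathcal T\mathbf P&=(\partial_z^{-1}\hat\theta+S)e_1+\varepsilon\partial_X^{-1}\mathcal N,\\
\mathcal N&=\Pi\big[\hat{\mathbf v}_t-\nu\hat{\mathbf v}_{zz}+f_0\hat{\mathbf v}^\perp+v\hat{\mathbf v}_x+w\hat{\mathbf v}_z+\hat v\tilde{\mathbf v}_x+\hat w\tilde{\mathbf v}_z\big].
\end{aligned}\tag{11}
$$

By (2), for $|x|\le L$,

$$
\mathcal F(\mathbf v)-\mathcal F(\tilde{\mathbf v})=\partial_x\big[(\mathcal T\mathbf P-\mathbf P)+(\mathbf P-\hat{\mathbf v}_x)-Se_1\big].\tag{12}
$$

The left side vanishes elsewhere. So we need only an approximate fixed point of $\mathcal T$.

Call $\mathbf P$ *admissible* if:

- $\|\mathbf P\|\le E_i$ on $I_i$ for $0\le i\le J$;
- $\|\mathbf P\|\le1/k$ in phases II and III;
- $\|\mathbf P\|'\le1/B$ in phase III.

The admissible profiles form a convex set containing $0$.

Let $\mathbf P$ be admissible. By (7) and (10), $\|u\|_1\lesssim\omega$ and $\|w\|_0+\|w_z\|_0\lesssim1$. Also $\|\hat w\|_0'\lesssim\|\mathbf P\|'+R^{-1/2}$. The three phases therefore contribute $O(k^{-15})$, $O(m\sigma)$ and $O(m^{4/5}\tau)=O(m^{-1/20})$ to $\int M\|\hat w\|'_0\,dt$. So $\int\kappa\,dt\lesssim\delta$, and Lemma 5 applies to $D$.

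Since $D\hat\theta=-\hat u\tilde T_X-\hat w\tilde T_z$, we obtain $\|\hat\theta(t)\|\lesssim N\int_0^t\|\mathbf P\|$. Hence, in all phases,

$$
\|\hat\theta\|\lesssim NhE_J+N(\sigma+\tau)\lesssim A .\tag{13}
$$

Put $H=N$ in phase I and $H=m$ afterwards. Then (8), (13) and Lemma 4(b) give

$$
\|\theta\|_0\lesssim1,\qquad \|T_z\|_0\lesssim H,\qquad \|T_X\|_{-1}\lesssim BH/M\le B .\tag{14}
$$

### 5.2 The main estimate

**Lemma 6.** *Let $\mathbf P$ be admissible and let $\dot{\mathbf P}$ be a profile. Put $d(t)=\|\dot{\mathbf P}(t)\|$ and $Z(t)=\int_0^td$. The derivative of $\mathcal T$ at $\mathbf P$ in the direction $\dot{\mathbf P}$ satisfies*

$$
\|\mathcal T'\dot{\mathbf P}(t)\|\lesssim m^{-4}d(t)+BZ(t)+\int_0^tBH\omega Z\,dt' .\tag{15}
$$

*Proof.* Dots denote derivatives in the direction $\dot{\mathbf P}$. They exist because solutions of smooth transport equations depend smoothly on parameters.

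Since $LB/\sigma\le1$ and $LM^2\le1$, the bounds (7) and (10) give $\|\dot{\mathcal N}\|\lesssim k^2d$. By Lemma 4(a) and (c),

$$\|\varepsilon\partial_X^{-1}\dot{\mathcal N}\|\lesssim Lk^2d\le m^{-4}d .$$

The temperature variation solves $D\dot\theta=-\dot uT_X-\dot wT_z$. To remove the large last term, put

$$\zeta=\int_0^t\dot w\,dt',\qquad r=\dot\theta+\zeta T_z .$$

Since $DT_z=-u_zT_X-w_zT_z$, we have

$$
Dr=-\dot uT_X+(u\zeta_X+w\zeta_z)T_z-\zeta(u_zT_X+w_zT_z).\tag{16}
$$

Here $\|\zeta\|+\|\zeta_z\|\lesssim Z$, $\ \|\zeta_X\|_{-3/2}\lesssim BZ$ and $\|u_z\|_1\lesssim M\omega$. By (14), $\|Dr\|\lesssim Bd+BH\omega Z$. Lemma 5 now bounds $\|r\|$ by the right side of (15).

Finally, $\zeta T_z=\gamma\zeta+(\zeta\theta)_z-\zeta_z\theta$ and $\|\theta\|_0\lesssim1$. Therefore

$$
\|\partial_z^{-1}(\zeta T_z)\|\lesssim Z .\tag{17}
$$

As $\dot\theta=r-\zeta T_z$, this proves (15). ∎

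**Lemma 7.** *The map $\mathcal T$ sends admissible profiles to admissible profiles, with a loss of radius at most $Cn^{-10}$.*

*Proof.* In phase I, integrate (15) along the segment from $0$ to $\mathbf P$, so that $d=\|\mathbf P\|$. Then

$$
Z\le2hE_i\ \text{ on }I_i,\qquad Z\le3hE_{i-1}\ \text{ on }[t_i,t_i+\sigma]\quad(i\ge1).\tag{18}
$$

Since $\mathcal T0=Se_1$, on $I_i$ we get

$$\|\mathcal T\mathbf P\|\lesssim a+(m^{-4}+h+Nh^2)E_i+\delta NhE_{i-1}\lesssim e^{-n}E_i .$$

The term with $E_{i-1}$ is absent when $i=0$. The factor $e^{-n}$ absorbs the implicit $Cn^C$, so $\|\mathcal T\mathbf P\|\le E_i$.

In phases II and III, (13) gives $\|\mathcal T\mathbf P\|\lesssim A+a+m^{-4}$, which is much smaller than $1/k$.

In phase III, the function $\Theta=\partial_z^{-1}\hat\theta$ satisfies

$$\Theta_t=-\partial_z^{-1}\big[(u\hat\theta)_X+(w\hat\theta)_z+\hat u\tilde T_X+\hat w\tilde T_z\big].$$

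Thus $\|\Theta_t\|\lesssim B+N\lesssim B$. By Lemma 4(d),

$$\|\mathcal T\mathbf P\|'\lesssim A/B+B\tau+a+m^{-4}.$$

This is much smaller than $1/B$, because $B^2\tau=m^{-9/20}$. ∎

### 5.3 The iteration and the force

Let $d_i=\sup_{I_i}d$. On $I_i$, the coefficient of $d_i$ in (15) is at most:

- $m^{-4}+h+Nh^2+\delta N\sigma$ in phase I;
- $m^{-4}+\sigma+m\sigma$ in phase II;
- $m^{-4}+B\tau+Bm\tau^2$ in phase III, where $Bm\tau^2=m^{-1/2}$.

Each of these is $O(\delta^2)$. Earlier intervals contribute $O(m^{6/5})\max_{l<i}d_l$. Hence

$$\sup_{I_i}\|\mathcal T'\dot{\mathbf P}\|\le\delta d_i+m^2\max_{l<i}d_l .$$

So on admissible profiles, $\mathcal T$ contracts the quantity $\max_i m^{-3i}d_i$ by the factor $2\delta$, up to the loss of radius.

Take $\mathbf P=\mathcal T^{n^8}0$. It is admissible, and at all times

$$
\|\mathcal T\mathbf P-\mathbf P\|\le m^{3(J+2)}(2\delta)^{n^8}\le k^{Cn^5-n^6/40}\le a^2 .\tag{19}
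$$

**This profile defines the flow $\mathbf v$ of Proposition 3.** If $f_0=0$ and $\bar V=0$, the second component of every iterate vanishes, so $V=0$.

By (5), the first and third terms of (12) have $C^n$ norm at most $m^{Cn}\varepsilon^{-n-1}a=m^{Cn}\varepsilon^{n-1}$. The second term vanishes for $|x|\le L/4$. By (5) and (10), its $C^n$ norm is at most $m^{Cn}\varepsilon^{1/2}$. Adding (9),

$$\|\mathcal F(\mathbf v)-\mathcal F(\bar{\mathbf v})\|_{C^n}\le k^{Cn-n^2/4}.$$

Also $\|\mathbf v-\bar{\mathbf v}\|_{W^{1,\infty}}\lesssim1/k$, by (10) and $LM\le1$. This proves Proposition 3(b).

## 6. Growth of the layer

Let $G=-\partial_z^{-2}$. On odd functions, this is the Dirichlet Green operator of $(0,\pi)$. Its kernel satisfies

$$\tfrac1\pi\min(z,z')\big(\pi-\max(z,z')\big)\ge\tfrac1\pi\sin z\sin z' .$$

### 6.1 The effect of one pulse

In phase I, write

$$\tilde D\hat\theta=-\hat u\tilde T_X-\hat w\tilde T_z+Y,\qquad Y=-\hat u\hat\theta_X-\hat w\hat\theta_z .$$

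On $I_i$ we have $\|Y\|\lesssim k^5AE_i\le E_i$.

Now put $\zeta=\int_0^t\hat w\,dt'$ and $r=\hat\theta+\zeta\tilde T_z$. Identity (16) holds for the flow $\tilde{\mathbf v}$, with $\hat u$ in place of $\dot u$ and with $Y$ added. By (7), (8) and (18), it takes the form

$$\tilde Dr=N\chi_R\,c\,b\,\zeta_X+e,\qquad \|e\|\lesssim(1+Nh+h\omega)E_i\quad\text{on }I_i .$$

For $t\in I_i$, the error has $\int_0^t\|e\|\lesssim\delta E_i$. The $l$-th pulse contributes $O(\delta NhE_{l-1})=O(E_l)$ to the time integral of the norm of the main term. Lemma 5 therefore gives $\|r\|\lesssim E_i$ on $I_i$.

Next,

$$\partial_tGr=G\tilde Dr-G\big[(\tilde ur)_X+(\tilde wr)_z\big].$$

The last term has norm $\lesssim\omega E_i$, so its time integral is $O(\delta E_i)$. As in (17), $\|G(\zeta\tilde T_z)\|\lesssim hE_i$.

We now measure errors on the line $X=0$, in the seminorm

$$[f]=\max_{j\le J+1}\,2^{-j}j!^{-2}\sup_z|\partial_X^jf(t,0,z)|\le\|f\| .$$

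Near that line, $\hat w=-\partial_z^{-1}P$. By (11) and (19),

$$\hat w=Gr+a\Big(\int_0^t\beta_0\Big)e^X\sin z+O(\delta E_i)\quad\text{on }I_i .$$

For $t\in[\sigma,t_1]$ no pulse has acted, and so $\hat w=ae^X\sin z+O(\delta E_0)$.

Let $i\ge1$. The seed and the pulses before the $i$-th contribute $O(E_{i-1})=O(\delta E_i)$. During the $i$-th pulse, with $b_i=b(t_i,\cdot)$,

$$\zeta_X=\int_{t_{i-1}+\sigma}^{t_i}\hat w_X\,dt'+O(\delta hE_{i-1}),\qquad b=b_i+O(k^3\sigma).$$

Consequently, for $1\le i\le J$ and $t\in[t_i+\sigma,t_{i+1}]$,

$$
\hat w(t)=\delta N\,G\Big(b_i^2\int_{t_{i-1}+\sigma}^{t_i}\hat w_X\,dt'\Big)+O(\delta E_i).\tag{20}
$$

### 6.2 Iterating the pulses

For $t\in[t_i+\sigma,t_{i+1}]$ define

$$w_i(t,z)=a^{-1}\delta^i\,\partial_X^{J+1-i}\hat w(t,0,z).$$

Recall that $\delta^2N=1/h$. Also $e^{n(J+1)}2^{J+1}(J+1)!^2\le e^{30n^6}$. So, uniformly in $z$,

$$w_0=\sin z+O(\delta e^{30n^6}),\qquad w_i=G\Big(b_i^2\,\frac1h\int_{t_{i-1}+\sigma}^{t_i}w_{i-1}\,dt'\Big)+O(\delta e^{30n^6}).$$

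Set $W_0=\sin z$, $W_i=G(b_i^2W_{i-1})$ and $W=W_J$. Since $|b_i|\le1$, $\sigma/h\le\delta$ and $G$ is bounded on $L^\infty$, induction gives

$$|w_J-W|\le\delta e^{n^7}.$$

By the kernel bound and (H3), $W_i\ge(\pi K)^{-i}\sin z$ on $[0,\pi]$. Thus

$$\|W\|_\infty\ge(\pi K)^{-J},\qquad \|W\|_{C^1}\le C^J .$$

Moreover, $W$ is concave on $[0,\pi]$ and vanishes at the endpoints. Hence $W\ge\pi^{-1}\|W\|_\infty\sin z$ there. Define

$$g=\frac{b(t_{J+1},\cdot)\,W}{\|W\|_\infty},\qquad \Lambda=a\delta^{-J-2}\|W\|_\infty .$$

By (4), $\delta^{1/4}A\le\Lambda\le A$. By (H1)–(H3) and the Cauchy–Schwarz inequality,

$$
|g|\le1,\qquad |g'|\le Ck^3,\qquad \int_0^\pi g^2\sin^2z\,dz\ge\pi^{-2}\int_0^\pi b^2\sin^4z\,dz\ge\pi^{-3}K^{-2}.\tag{21}
$$

At $t=t_{J+1}$ and $X=0$ we have

$$\hat\theta_X=-Nb\,\zeta_X+O(E_J),\qquad \zeta_X=\int_{t_J+\sigma}^{t_{J+1}}\hat w_X\,dt'+O(\delta hE_J).$$

Inserting the estimate for $w_J$ and using (4), we conclude that at this time, on $X=0$,

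$$
\hat\theta_X=-\Lambda\big(g+O(\delta^{1/2})\big),\qquad \hat w_X=\delta^2\Lambda\Big(\frac W{\|W\|_\infty}+O(\delta^{1/2})\Big).\tag{22}
$$

### 6.3 Proof of Proposition 3(c)

By (4), (21) and (22), each of $|\hat\theta_X|$ and $|\hat w_X|$ exceeds $k^{-22}$ at some point at time $t_{J+1}$. The first derivatives of $\hat\theta_X$ and $\hat w_X$ in $(X,z)$ are $O(k^5A)$, hence at most $1$. By (7) and (8), $|\tilde\theta_X|+|\tilde w_X|\le k^{-24}$.

So each of $\theta_X$ and $w_X$ has modulus at least $k^{-23}$ on some square of side $k^{-23}$ in the $(X,z)$-plane. Returning to $x=\varepsilon X$, the $C^{1/n}$ norms of $\theta$ and $w$ are at least $k^{-46}\varepsilon^{-1/n}$. Their $W^{1,1+1/n}$ norms are at least $k^{-69}\varepsilon^{-1/(n+1)}$. Both numbers exceed $n$.

## 7. The new flow is ready at level $n+1$

In phase II,

$$\hat\theta_t=-\delta\beta_{J+1}\chi_R\cos(mz)\,\hat\theta_X+e,\qquad \|e\|\lesssim m .$$

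By (13), $|\partial_X^i\partial_z^j\hat\theta|\lesssim m^jA$ for $i+j\le3$.

Differentiate the equation and integrate in time on $X=0$, using $\sigma m\le\delta^2A$. This shows that $\hat\theta_X$ and $m^{-1}\hat\theta_{Xz}$ change by only $O(\delta A)$ during phase II. At the start of the phase, $\hat\theta_z$ and $\hat\theta_{Xz}$ are $O(k^5A)$, by the phase I bound. On $X=0$ we also have

$$\hat\theta_{zt}=\delta\beta_{J+1}\big[m\sin(mz)\,\hat\theta_X-\cos(mz)\,\hat\theta_{Xz}\big]+O(m^2).$$

Integrating this gives

$$\hat\theta_z(s_+,0,z)=\delta m\sin(mz)\,\hat\theta_X(t_{J+1},0,z)+O(\delta^2mA).$$

Set

$$N_+=2\delta m\Lambda,\qquad k_+=k^{n^2}=\varepsilon^{-2}.$$

Then $k^{1978}\le N_+\le m$. Hence $k_+\ge\exp(4^{n+1})$ and $k_+^{1/(n+1)^2}\le N_+\le k_+$. Also $N_+^{-7/8}\le k^{-1700}=\tau$, so the new window lies in phase III.

Since $\tilde\theta_z=O(N)$, formula (22) gives

$$
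\theta_z(s_+,0,z)=-\tfrac12N_+\big(g(z)\sin mz+O(\delta^{1/2})\big).\tag{23}
$$

By (21) and one integration by parts,

$$
\int_0^\pi g^2\sin^2(mz)\sin^2z\,dz=\frac12\int_0^\pi g^2\sin^2z\,dz+O(k^3/m)\ge C^{-1}K^{-2}.\tag{24}
$$

*Conditions (H2) and (H3).* In phase III we have $c=0$. Since $\hat v$ vanishes on $x=0$, so does $v$. The bounds in Sections 4 and 5 give $|v_x|+|\theta|\le n+1$ on this line.

On the line we therefore have

$$(\partial_t+w\partial_z)T_z=-w_zT_z,\qquad |w_z|\le n+1,\qquad w=0\ \text{ at }z=0,\pi .$$

Along trajectories in $(0,\pi)$, the quantities $T_z$, $\sin z$ and $dz$ change by factors $1+O(\tau)$. Also $|\gamma|\le\delta N_+$. Thus (23) and (24) imply, throughout phase III,

$$|\theta_z(t,0,z)|\le N_+,\qquad \int_0^\pi\theta_z(t,0,z)^2\sin^2z\,dz\ge C^{-1}K^{-2}N_+^2\ge\exp(-3^{n+1})N_+^2 .$$

*Condition (H1).* The pair $(\mathbf v-\bar{\mathbf v},\theta-\bar\theta)$ has $\|\cdot\|_0$ norm at most $1$ at radius $\frac12$. Its derivatives of order $\alpha$ in $(t,x,z)$ are therefore at most $|\alpha|!^2(2m/\varepsilon)^{|\alpha|}$. Adding the old bound (H1) gives (H1) with $k_+$ in place of $k$.

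So $\mathbf v$ is ready at level $n+1$ at time $s_+$. This completes the proof of Proposition 3, and hence of Theorems 1 and 2. ∎
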